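\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bd}{\partial_\infty\Gamma}

\begin{document}

\title{A length inequality that characterizes Hitchin representations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Zariski dense representation of a closed surface group in a semisimple Lie group is Hitchin if and only if its translation lengths satisfy $\ell(AB)\leq\ell(A)+\ell(B)$ whenever $A$ and $B$ cross. Applied to other length functions, the same inequality characterizes Zariski dense $\Theta$-positive representations and implies a collar lemma.
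\end{abstract}

\maketitle

\section{Introduction.}

Throughout, $\Gamma$ is the fundamental group of a closed oriented surface $S$ of genus at least $2$, and $G$ is the group of real points of a non-trivial connected semisimple adjoint algebraic group over $\R$ without compact factors. Complex groups are regarded as real groups, and the Zariski topology is the real one unless we say otherwise. When $G$ is split, a representation $\rho:\Gamma\to G$ is called \emph{Hitchin} if it can be deformed to the composition of a Fuchsian representation with a principal homomorphism $PSL(2,\R)\to G$ \cite{Hit}.

The lengths of a Hitchin representation behave much like lengths of curves on a surface. An early instance is the collar lemma of Lee-Zhang \cite{LZ}, which prevents two intersecting curves from both being short. Lee and Zhang showed that this fails for quasi-Fuchsian representations, and they left open whether Hitchin lengths come from a metric on $S$. Martone-Zhang \cite{MZ} later realized these lengths as intersection numbers with geodesic currents. Both results have since been extended to all $\Theta$-positive representations \cite{BGLPW}. These arguments start from a boundary curve with strong positivity properties and deduce inequalities between lengths.

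This paper goes in the opposite direction: we show that one inequality between lengths forces the whole structure. A non-identity element $A\in\Gamma$ has an attracting fixed point $A^+$ and a repelling fixed point $A^-$ in the circle $\bd$. Say that $A$ and $B$ \emph{cross} if $A^-,B^-,A^+,B^+$ are distinct and in cyclic order. (Here and below, either direction around the circle is allowed.) A function $\ell:\Gamma\to\R$ satisfies the \emph{crossing inequality} if
\[\ell(AB)\leq \ell(A)+\ell(B)\quad\text{whenever $A$ and $B$ cross.}\]
The length function of any metric on $S$ has this property, since two curves that cross can be joined at a common point.

Equip the symmetric space of $G$ with any $G$-invariant Riemannian metric, and let $\ell_\rho(A)$ be the translation length of $\rho(A)$. In a symmetric space of large dimension, the axes of $\rho(A)$ and $\rho(B)$ have no reason to meet when $A$ and $B$ cross. Our main result says exactly when the inequality survives.

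\begin{thm}\label{main}
Let $\rho:\Gamma\to G$ be a Zariski dense representation. Then $\ell_\rho$ satisfies the crossing inequality if and only if $G$ is split and $\rho$ is Hitchin.
\end{thm}

We do not assume that $\rho$ is discrete, faithful or Anosov, or that it has a boundary map. For example, let $\rho:\Gamma\to PSL(n,\C)$ be unbounded and Zariski dense over $\C$, so that its real Zariski closure is $PSL(n,\C)$ or a non-compact real form. Then $\rho$ is conjugate to a Hitchin representation in $PSL(n,\R)$ exactly when
\[A\mapsto\bigg(\sum_{i=1}^n\big(\log|\mu_i(A)|\big)^2\bigg)^{1/2}\]
satisfies the crossing inequality, where the $\mu_i(A)$ are the eigenvalues of $\rho(A)$.

Theorem \ref{main} has a version for each flag manifold of $G$. Let $\af$ be a Cartan subspace, $\Delta$ the set of simple restricted roots, $\g_\alpha$ the root spaces, $\omega_\alpha$ the fundamental weights, $\iota$ the opposition involution and $\lambda:G\to\af$ the Jordan projection. By a \emph{dominant weight} we mean a non-zero sum $\chi=\sum n_\alpha\omega_\alpha$ with integers $n_\alpha\geq0$. Its \emph{support} is $\{\alpha:n_\alpha>0\}$, and we put
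\[\ell^\chi_\rho(A):=\chi\big(\lambda(\rho(A))\big).\]
The length used in \cite{LZ} is the case $G=PGL(n,\R)$, $\chi=\omega_1+\omega_{n-1}$. The notion of $\Theta$-positivity, due to Guichard-Wienhard \cite{GW2}, is recalled in Section \ref{general}.

\begin{thm}\label{weights}
Let $\chi$ be a dominant weight, and let $\Theta\subset\Delta$ be the union of the supports of $\chi$ and $\chi\circ\iota$. Let $\rho:\Gamma\to G$ be Zariski dense, and suppose that $\ell^\chi_\rho$ satisfies the crossing inequality. Then:
\begin{enumerate}
\item $\rho$ is $\Theta$-Anosov, and in particular discrete and faithful. Its limit curve is rectifiable, and $\dim\g_\alpha=1$ for all $\alpha\in\Theta$.
\item For every $\alpha\in\Theta$, the function $\ell_\rho^{\omega_\alpha}$ satisfies the crossing inequality strictly.
\item If $G$ has a $\Theta$-positive structure, then $\rho$ is $\Theta$-positive.
\end{enumerate}
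Conversely, $\ell^\chi_\rho$ satisfies the crossing inequality for every $\Theta$-positive $\rho$.
\end{thm}

Thus, among Zariski dense representations, the same inequality cuts out the Hitchin representations, the maximal representations in Hermitian groups of tube type, and the positive representations in $SO(p,q)$ and in the exceptional groups. In particular, when $G$ has a $\Theta$-positive structure, every Zariski dense representation that is $P_\Theta$-positively ratioed in the sense of \cite{MZ} is $\Theta$-positive. This is the converse of Corollary B of \cite{BGLPW}.

In both theorems, the passage from positivity to the inequality is a short consequence of known results, and the new content is the other direction. The characterizations of Hitchin representations by Labourie \cite{Lab1,Lab2}, Guichard \cite{Gui} and Fock-Goncharov \cite{FG} are in terms of data on $\bd$, namely a Frenet curve, a cross ratio of rank $n$, or a positive curve. We will construct a positive curve from the lengths. Mart\'inez-Granado and Thurston \cite{MGT} characterized the functions on curves that are dual to geodesic currents by means of smoothing inequalities, of which the crossing inequality is one. Glorieux \cite{Glo} asked whether the lengths of a quasi-Fuchsian manifold are dual to a current, and Fricker-Furman \cite{FF} proved that they come from a negatively curved metric on $S$ only in the Fuchsian case.

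Zariski density can be removed from Theorem \ref{main} as follows. The connectedness assumption always holds after passing to a finite cover of $S$.

\begin{cor}\label{all}
Let $\rho$ be an isometric action of $\Gamma$ on a symmetric space of non-compact type, whose Zariski closure $H$ is Zariski connected. Let $\bar\rho$ be the induced representation in the adjoint group of the product of the non-compact simple factors of $H$. The translation lengths of $\rho$ satisfy the crossing inequality if and only if there are no such factors or $\bar\rho$ is Hitchin.
\end{cor}

Next, we determine which length functions come from the surface.

\begin{cor}\label{metric}
Let $\rho:\Gamma\to G$ be Zariski dense and let $\chi=\chi\circ\iota$ be a dominant weight. Then $\ell^\chi_\rho$ is the marked length spectrum of a length metric on $S$ if and only if it satisfies the crossing inequality. If $\chi$ has support $\Delta$, this happens exactly when $\rho$ is Hitchin.
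\end{cor}

Finally, the crossing inequality implies a collar lemma, whether or not there is a positive structure. For $\rho:\Gamma\to SL(n,\C)$, let $l_\rho(A)$ be the logarithm of the ratio between the largest and the smallest modulus of an eigenvalue of $\rho(A)$.

\begin{cor}\label{collar}
Let $\rho:\Gamma\to SL(n,\C)$ be irreducible and unbounded, with Zariski connected Zariski closure. If $l_\rho$ satisfies the crossing inequality, then $\rho$ is discrete and faithful, and
\[\big(e^{l_\rho(A)}-1\big)\big(e^{l_\rho(B)}-1\big)>4\quad\text{whenever $A$ and $B$ cross.}\]
\end{cor}

\tableofcontents

\section{Proof of Theorems.}

Section \ref{boundary} collects the facts about $\bd$ that we need. Section \ref{QF} treats quasi-Fuchsian representations, where the mechanism is easiest to see. In Section \ref{cross} we turn the crossing inequality into an inequality between cross ratios, and in Section \ref{curve} we use it to build a rectifiable limit curve and to find its tangent directions. The proofs are completed in Section \ref{general}.

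\subsection{The boundary of the group.}\label{boundary}
The action of $\Gamma$ on $\bd$ is minimal, preserves the orientation, and has cyclic point stabilizers. Moreover, for every $y\in\bd$ there are $\gamma_n\in\Gamma$ and points $a\neq b$ with
\begin{equation}\label{conical}
\gamma_n^{-1}y\to a,\qquad \gamma_n^{-1}z\to b\ \text{ for }z\neq y,\qquad \gamma_nt\to y\ \text{ for }t\neq b,
\end{equation}
locally uniformly in $z$ and $t$. To obtain them, fix a hyperbolic metric on $S$, take orbit points that follow a geodesic ray to $y$, and pass to a subsequence.

\begin{lem}\label{order}
If $A$ and $B$ cross, then $A^-,\ B^-,\ (AB)^+,\ B\cdot(AB)^+$ are distinct and in cyclic order.
\end{lem}

\begin{proof}
Let $J$ be the closed arc from $A^+$ to $B^+$ that avoids $A^-$ and $B^-$. Both $A$ and $B$ map $J$ into itself, and $AB$ maps $J$ into its interior. Hence $(AB)^+$ lies in the interior of $J$, and $B$ moves it strictly towards $B^+$.
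\end{proof}

Let $\F$ be the full flag manifold of $G$, and let $\rho:\Gamma\to G$ be Zariski dense. Call $C\in\Gamma$ \emph{loxodromic} if $\lambda(\rho(C))$ lies in the open Weyl chamber. Then $\rho(C)$ has attracting and repelling flags $\rho(C)^\pm\in\F$, and its positive powers move every flag transverse to $\rho(C)^-$ towards $\rho(C)^+$. By Benoist \cite{Ben} (see also Chapter 6 of \cite{BQ}), the vectors $\lambda(\rho(C))$ with $C$ loxodromic span $\af$. Put
\[\widehat C^\pm:=(C^\pm,\rho(C)^\pm),\qquad E:=\{\widehat C^+:C\text{ loxodromic}\}\subset\bd\times\F,\]
and let $\Lambda$ be the closure of $E$. Both sets are $\Gamma$-invariant, and $\Lambda$ projects onto $\bd$. Two elements of $\Gamma$ with the same attracting point have a common positive power, so there is at most one point of $E$ over each point of $\bd$.

\begin{lem}\label{dense}
\begin{enumerate}
\item Given $z_1,\dots,z_m\in\bd\times\F$ and a loxodromic $C$, there is $\gamma\in\Gamma$ so that $C^n\gamma z_i\to\widehat C^+$ for all $i$.
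\item If an open set $O\subset\bd\times\F$ meets $\Lambda$, then the flags of the points of $E\cap O$ are Zariski dense in $\F$.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of (1). Write $z_i=(t_i,F_i)$. We need $\rho(\gamma)F_i$ to be transverse to $\rho(C)^-$, which is a non-empty Zariski open condition on $\rho(\gamma)$. We also need $\gamma t_i\neq C^-$, which excludes at most one coset of a cyclic subgroup, and the image of such a coset is not Zariski dense. So some $\gamma$ meets all the conditions.

Proof of (2). The set $O$ contains some $\widehat C^+$. By (1) and compactness, finitely many translates of $O$ cover $\bd\times\F$. The flags of $E$ form a non-empty $\rho(\Gamma)$-invariant set, which is therefore Zariski dense. As $\F$ is irreducible, the flags of $E\cap\gamma O$ are Zariski dense for some $\gamma$, and hence for $\gamma=1$.
\end{proof}

\subsection{Proof in the quasi-Fuchsian case.}\label{QF}
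This subsection is an illustration and is not used later. Let $\rho:\Gamma\to PSL(2,\C)$ be quasi-Fuchsian and satisfy the crossing inequality. We show that $\rho$ is Fuchsian. Identify $\bd$ with the limit set, which we may assume lies in $\C$. If $A$ and $B$ cross, so do $A^n$ and $B^n$, and
\[\ell_\rho(A^n)+\ell_\rho(B^n)-\ell_\rho(A^nB^n)\longrightarrow 2\log\frac{|A^--A^+|\,|B^--B^+|}{|A^--B^+|\,|B^--A^+|}.\]
The pairs $(A^-,A^+)$ are dense, so $|x-y||x'-y'|\geq|x-y'||x'-y|$ whenever $x,x',y,y'$ are in cyclic order. In other words, $z\mapsto\log|z-x|-\log|z-x'|$ is monotone on both arcs of the limit set bounded by $x$ and $x'$.

Suppose that the limit set is not a round circle, and let $z_0$ be a point of it. There are then limit points $x_0,x_1,x_2\neq z_0$ such that the three numbers $1/(z_0-x_i)$ are not collinear. The two functions $\log|z-x_i|-\log|z-x_0|$, $i=1,2$, form a coordinate system near $z_0$, and both are monotone along the limit set there. So the limit set is rectifiable, which contradicts Bowen's theorem \cite{Bow}.

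In general we must construct the limit curve, and we replace Bowen's theorem by a study of its tangent directions.

\subsection{From lengths to cross ratios.}\label{cross}
For $\Theta\subset\Delta$, let $P_\Theta$ be the standard parabolic subgroup, with $P_\Delta$ minimal, and let $\F_\Theta=G/P_\Theta$. By a \emph{proximal module} we mean a non-trivial irreducible real algebraic representation $V$ of $G$ whose highest restricted weight space is a line. By Tits \cite{Tit}, every dominant weight has a positive multiple that is the highest weight of a proximal module.

Let $V$ be a proximal module whose highest weight $\chi$ has support $\Theta$. Fix a Euclidean norm on $V$. The stabilizer of a flag $x\in\F$ preserves a unique line in $V$ and a unique line in $V^*$. Let $v_x$ and $f_x$ be unit vectors on these lines, and set
\[k_V(x,y):=|f_x(v_y)|,\qquad b_V(x,x',y,y'):=\frac{k_V(x,y)\,k_V(x',y')}{k_V(x,y')\,k_V(x',y)}.\]
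We use the following standard facts (see \cite{BQ,GW1}). The map $y\mapsto[v_y]$ induces an embedding of $\F_\Theta$ in the projective space of $V$, and $x\mapsto[f_x]$ factors through $\F_{\iota\Theta}$. We have $k_V(x,y)>0$ exactly when the images of $x$ in $\F_{\iota\Theta}$ and of $y$ in $\F_\Theta$ are transverse. The cross ratio $b_V$ is $G$-invariant. The spectral radius of $g\in G$ on $V$ is $e^{\chi(\lambda(g))}$. We apply $k_V$ and $b_V$ to points of $\Lambda$ by way of their flags.

\begin{lem}\label{formula}
Let $\Theta=\iota\Theta$, let $\rho$ be $\Theta$-Anosov with limit curve $\xi$, and let $V$ be a proximal module whose highest weight $\chi$ is supported in $\Theta$. If $b_V>1$ on the image under $\xi$ of every cyclically ordered quadruple, then $\ell_\rho^\chi$ satisfies the crossing inequality strictly.
\end{lem}

\begin{proof}
Let $A$ and $B$ cross, and put $c=(AB)^+$. We omit $\rho$ and $\xi$ from the notation. The covectors $f_{A^-}$, $f_{B^-}$ and the vector $v_c$ belong to the eigenvalues of largest modulus of $A$, $B$ and $AB$ respectively. Hence
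\[e^{\ell^\chi(A)}=\frac{|f_{A^-}(ABv_c)|}{|f_{A^-}(Bv_c)|}=e^{\ell^\chi(AB)}\frac{|f_{A^-}(v_c)|}{|f_{A^-}(Bv_c)|},\qquad e^{\ell^\chi(B)}=\frac{|f_{B^-}(Bv_c)|}{|f_{B^-}(v_c)|}.\]
Thus $\ell^\chi(A)+\ell^\chi(B)-\ell^\chi(AB)=\log b_V(A^-,B^-,c,Bc)$, which is positive by Lemma \ref{order}.
\end{proof}

From now until the end of Section \ref{curve}, $\rho$ is Zariski dense. Say that $\rho$ is \emph{$V$-monotone} if
\begin{equation}\label{star}
k_V(x,y)\,k_V(x',y')\geq k_V(x,y')\,k_V(x',y)
\end{equation}
for all $x,x',y,y'\in\Lambda$ that lie over four distinct points in cyclic order. Recovering cross ratios from lengths of long products is an idea of Otal \cite{Ota} and Benoist \cite{Ben}. To deal with the Riemannian length, which is not linear in $\lambda$, we insert a much longer factor in the middle of each product.

\begin{prop}\label{monotone}
\begin{enumerate}
\item If $\chi$ is the highest weight of a proximal module $V$ and $\ell^\chi_\rho$ satisfies the crossing inequality, then $\rho$ is $V$-monotone.
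\item If $\ell_\rho$ satisfies the crossing inequality, then $\rho$ is $V$-monotone for some proximal module $V$ whose highest weight has support $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{dense}(2) and continuity, it is enough to check (\ref{star}) when
\[x=\widehat X^-,\quad x'=\widehat{X'}^-,\quad y=\widehat Y^+,\quad y'=\widehat{Y'}^+\]
for loxodromic $X,X',Y,Y'\in\Gamma$, and the flags of $x,x'$ are transverse to those of $y,y'$. Let $C$ be any loxodromic element. By Zariski density, after conjugating $C$ we may assume that $\rho(C)^+$ is transverse to $\rho(Y)^-$ and $\rho(Y')^-$, and that $\rho(C)^-$ is transverse to $\rho(X)^+$ and $\rho(X')^+$. The corresponding points of $\bd$ are then distinct as well. Put
\[A_n:=Y^nC^{n^3}X^n,\qquad B_n:=Y'^nC^{n^3}X'^n.\]
We write $\lambda(\gamma)$ for $\lambda(\rho(\gamma))$.

Let $W$ be any proximal module, with highest weight $\psi$. If $Z$ is loxodromic, then the $m$th power of $\rho(Z)$ on $W$, divided by its eigenvalue of largest modulus, converges to the rank one projection $\pi_Z$ proportional to $v_{\rho(Z)^+}\otimes f_{\rho(Z)^-}$. Dividing each factor in this way, we see that $\rho(A_n)$, $\rho(B_n)$ and $\rho(A_nB_n)$ converge to $\pi:=\pi_Y\pi_C\pi_X$, $\pi':=\pi_{Y'}\pi_C\pi_{X'}$ and $\pi\pi'$. By our choice of $C$, the maps $\pi$ and $\pi'$ are non-zero multiples of $v_y\otimes f_x$ and $v_{y'}\otimes f_{x'}$. So all three limits have rank one and non-zero trace. Since the spectral radius is continuous,
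\[\psi\big(\lambda(A_n)+\lambda(B_n)-\lambda(A_nB_n)\big)\longrightarrow\log\bigg|\frac{\tr\,\pi\cdot\tr\,\pi'}{\tr\,\pi\pi'}\bigg|=\log b_W(x,x',y,y').\]
The weights $\psi$ span $\af^*$. Therefore $\lambda(A_n)+\lambda(B_n)-\lambda(A_nB_n)$ converges to a vector $\beta\in\af$ that does not depend on $C$, and $\psi(\beta)=\log b_W(x,x',y,y')$ for all $W$. The same limits show that
\[\lambda(A_n)-n^3\lambda(C),\qquad\lambda(B_n)-n^3\lambda(C),\qquad\lambda(A_nB_n)-2n^3\lambda(C)\]
are all $O(n)$. Running the argument for a Fuchsian representation on $\R^2$, we also see that $A_n^-,B_n^-,A_n^+,B_n^+$ converge to $X^-,X'^-,Y^+,Y'^+$. So $A_n$ and $B_n$ cross for large $n$.

Proof of (1). The crossing inequality gives $\chi(\beta)\geq0$, which is (\ref{star}).

Proof of (2). We have $\ell_\rho(\gamma)=\|\lambda(\gamma)\|$ for an inner product $\langle\cdot,\cdot\rangle$ on $\af$ that is invariant under the Weyl group. For fixed $v\neq0$ and $w_n=O(n)$,
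\[\|n^3v+w_n\|=n^3\|v\|+\langle v,w_n\rangle/\|v\|+O(1/n).\]
It follows that
\[\ell_\rho(A_n)+\ell_\rho(B_n)-\ell_\rho(A_nB_n)\longrightarrow\langle\lambda(C),\beta\rangle/\|\lambda(C)\|.\]
Thus $\langle\lambda(C),\beta\rangle\geq0$ for every loxodromic $C$ and every quadruple as above. The linear forms $\langle\lambda(C),\cdot\rangle$ span $\af^*$, and each is a combination of the $\omega_\alpha$ with all coefficients positive. The convex cone that they generate has non-empty interior, so it contains the highest weight $\chi$ of a proximal module. This weight has support $\Delta$, and $\chi(\beta)\geq0$ for every quadruple.
\end{proof}

\subsection{Properties of the limit curve.}\label{curve}
In this subsection, $\rho$ is $V$-monotone, and the highest weight $\chi$ of $V$ has support $\Theta=\iota\Theta$. Then $k:=k_V$ is a function on $\F_\Theta\times\F_\Theta$. Let $\Lambda_\Theta$ be the image of $\Lambda$ in $\bd\times\F_\Theta$.

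\begin{lem}\label{separate}
Let $W$ be a proximal module, let $y_1,y_2$ be flags and let $c>0$. If $k_W(x,y_1)=c\,k_W(x,y_2)$ for all $x\in\Lambda$ over some open interval, then $[v_{y_1}]=[v_{y_2}]$.
\end{lem}

\begin{proof}
By Lemma \ref{dense}(2), the product $f_x(v_{y_1}-cv_{y_2})\cdot f_x(v_{y_1}+cv_{y_2})$ vanishes for all $x\in\F$. Since $\F$ is irreducible, one factor vanishes identically, and the $f_x$ span $W^*$.
\end{proof}

\begin{prop}\label{graph}
The set $\Lambda_\Theta$ is the graph of a continuous equivariant map $\xi:\bd\to\F_\Theta$ that sends distinct points to transverse flags. The curve $\xi$ is rectifiable.
\end{prop}

\begin{proof}
\emph{Transversality.} Let $x,y\in\Lambda_\Theta$ lie over distinct points. By Lemma \ref{dense}(2), there are $x',y'\in\Lambda_\Theta$ such that $x,x',y,y'$ are in cyclic order and $k(x,y')k(x',y)>0$. Then (\ref{star}) gives $k(x,y)>0$.

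We may now divide in (\ref{star}). It says that for $x,x'\in\Lambda_\Theta$ over distinct points, the function
\[h_{x,x'}:=k(x,\cdot)/k(x',\cdot)\]
is monotone on the part of $\Lambda_\Theta$ over either open arc between these points. Here monotonicity compares values over distinct points of the arc.

\emph{One-sided limits.} Consider two sequences in $\Lambda_\Theta$ whose base points tend to $b\in\bd$ strictly from the same side, and whose flags tend to $b_1$ and $b_2$. Take an open interval not containing $b$. By monotonicity, $h_{x,x'}(b_1)=h_{x,x'}(b_2)$ for all $x,x'$ over distinct points of this interval. So $k(x,b_1)/k(x,b_2)$ is constant there, and $b_1=b_2$ by Lemma \ref{separate}.

\emph{Continuity.} Let $y_1,y_2\in\Lambda_\Theta$ lie over the same point $y$, and take $\gamma_n,a,b$ as in (\ref{conical}). We may assume that $\gamma_nb$ converges. Choose a non-degenerate closed interval $I$ that contains neither $y$ nor this limit. The intervals $\gamma_n^{-1}I$ converge to $b$ and eventually do not contain it. After passing to a subsequence, they all lie on the same side of $b$.

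Let $x,x'\in\Lambda_\Theta$ lie over $I$. Along a further subsequence, $\gamma_n^{-1}x$ and $\gamma_n^{-1}x'$ converge, and they have the same limit by the previous step. We may also assume that $\gamma_n^{-1}y_1$ and $\gamma_n^{-1}y_2$ converge, necessarily to points over $a\neq b$. By invariance and continuity of the cross ratio, $b_V(x,x',y_1,y_2)=1$. Lemma \ref{separate} gives $y_1=y_2$. So $\Lambda_\Theta$ is the graph of a map $\xi$, which is continuous because its graph is compact.

\emph{Rectifiability.} Let $J\neq\bd$ be a closed arc. By Lemma \ref{dense}(2), there are $t_0,\dots,t_d\notin J$ such that the $f_{\xi(t_i)}$ form a basis of $V^*$. The affine coordinates $f_{\xi(t_i)}(v_{\xi(t)})/f_{\xi(t_0)}(v_{\xi(t)})$ are continuous and nowhere zero for $t\in J$, and their absolute values are monotone. So they have bounded variation on $J$. Two such arcs cover the circle.
\end{proof}

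A Zariski dense representation with a continuous, equivariant and transverse map $\bd\to\F_\Theta$ is $\Theta$-Anosov, with that map as its limit curve (Theorem 4.11 of \cite{GW1}). So $\rho$ is $\Theta$-Anosov.

Call $t\in\bd$ \emph{regular} if, in a chart of $\F_\Theta$, the unit vectors
\[\pm\frac{\xi(s)-\xi(t)}{|\xi(s)-\xi(t)|}\]
converge as $s\to t$, where the sign is $+$ when $s$ comes after $t$ and $-$ otherwise. The limit spans a ray $\tau(t)\subset T_{\xi(t)}\F_\Theta$. These notions do not depend on the chart and are $\Gamma$-equivariant. As $\xi$ is injective, we can parameterize $\bd$ by its arc length. Then $\xi$ is Lipschitz, and almost every $t$ is regular with $0\neq\xi'(t)\in\tau(t)$.

Let $o,o^-\in\F_\Theta$ be the flags fixed by $P_\Theta$ and by the standard opposite parabolic subgroup, and let $L$ be their common stabilizer. Let $\uf$ and $\uf^-$ be the nilradicals of the two parabolic subalgebras, and put $U=\exp\uf$. We identify $T_o\F_\Theta=\uf^-$ and $T_{o^-}\F_\Theta=\uf$. For $\alpha\in\Theta$, let $\uf_{\pm\alpha}$ be the sum of the root spaces $\g_{\pm\beta}$ with $\beta-\alpha$ in the span of $\Delta\setminus\Theta$. It is an irreducible module for the identity component $L^\circ$ (see \cite{GW2}).

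Say that a tangent vector of $\F_\Theta$ has \emph{type $\alpha$} if it is a $G$-translate of a non-zero vector of $\g_{-\alpha}\subset T_o\F_\Theta$. These are the directions of the $\alpha$-photons of \cite{BGLPW}. The group $U$ acts trivially on $\uf_{-\alpha}\subset T_o\F_\Theta$. So the vectors of type $\alpha$ at $o$ are the non-zero vectors of $\Ad(L)\g_{-\alpha}\subset\uf_{-\alpha}$, and a vector has at most one type. At $o^-$, they are the non-zero vectors of $\Ad(L)\g_{\iota\alpha}$.

\begin{prop}\label{tangent}
At every regular point, the tangent ray has type $\alpha$ for some $\alpha\in\Theta$. Every $\alpha\in\Theta$ occurs, and satisfies $\dim\g_\alpha=1$.
\end{prop}

\begin{proof}
Let $y$ be regular, pick $x\neq y$, and conjugate so that $(\xi(y),\xi(x))=(o,o^-)$. Take $\gamma_n,a,b$ as in (\ref{conical}). The transverse pairs $\rho(\gamma_n)^{-1}(o,o^-)$ converge to $(\xi(a),\xi(b))$. So they can be written as $h_n(o,o^-)$ with $h_n\to h$ in $G$, and then $\rho(\gamma_n)h_n\in L$. By the Cartan decomposition of $L$,
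\[\rho(\gamma_n)h_n=m_n\exp(H_n)m_n',\]
where $m_n,m_n'$ lie in a compact subgroup of $L$, and $H_n\in\af$ satisfies $\beta(H_n)\geq0$ for $\beta\in\Delta\setminus\Theta$. We may assume that $m_n\to m$ and $m_n'\to m'$.

For $t\neq a,b$ and large $n$, write $m_n'h_n^{-1}\xi(t)=\exp(Z_n(t))\cdot o$ with $Z_n(t)\in\uf^-$. Then $Z_n(t)\to Z(t)$, where $m'h^{-1}\xi(t)=\exp(Z(t))\cdot o$. By Lemma \ref{dense}(2), the vectors $Z(t)$ are Zariski dense in $\uf^-$. In the exponential chart $\uf^-$ around $o$, the point $\xi(\gamma_nt)$ is
\[\Ad(m_n)\Ad(\exp H_n)Z_n(t).\]
It tends to $0$ since $\gamma_nt\to y$. Choosing $t$ so that $Z(t)$ has a non-zero component in each root space, we find that $\alpha(H_n)\to+\infty$ for all $\alpha\in\Theta$.

Pass to a subsequence along which a fixed $\alpha\in\Theta$ minimizes $\alpha(H_n)$ over $\Theta$. Each root $\beta$ of $\uf$ is a sum of simple roots, at least one of which is in $\Theta$. So $\beta(H_n)\geq\alpha(H_n)$ for large $n$. Along a further subsequence, the maps $e^{\alpha(H_n)}\Ad(\exp H_n)$ therefore converge on $\uf^-$ to a linear map $T$, which is the identity on $\g_{-\alpha}$.

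For $t\neq a,b$, the points $\gamma_nt$ are eventually different from $y$. Since $y$ is regular, the secant lines through $\xi(y)$ and $\xi(\gamma_nt)$ converge to the line containing $\tau(y)$. Hence $\Ad(m)TZ(t)$ lies on this line for all such $t$. By Zariski density, $T$ has rank one. We conclude that $\dim\g_{-\alpha}=1$ and $\tau(y)\subset\Ad(m)\g_{-\alpha}$.

Finally, let $\alpha\in\Theta$ be arbitrary. The projection $\F_\Theta\to\F_{\{\alpha\}}$ kills all vectors whose type is not $\alpha$. The projection of $\xi$ is Lipschitz, and it is not constant by Zariski density. So $\alpha$ is the type of some regular point.
\end{proof}

Let $\kappa$ be the Killing form, and let $(\cdot,\cdot)$ be the induced inner product on $\af^*$. For $g\in G$ and tangent vectors $p$ at $g\cdot o^-$ and $q$ at $g\cdot o$, put
\[\Omega(p,q):=-\kappa(g^{-1}p,g^{-1}q).\]
As $\kappa$ is $L$-invariant, this is a well-defined continuous pairing between the tangent spaces at transverse flags.

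Let $W$ be a proximal module whose highest weight $\psi$ is supported in $\Theta$. We claim that if $q$ has type $\alpha$, then the mixed second derivative of $\log k_W$ is
\begin{equation}\label{hessian}
\partial_p\partial_q\log k_W=(\psi,\alpha)\,\Omega(p,q).
\end{equation}
Indeed, we may take $p\in\uf$ and $q\in\uf_{-\alpha}$. Put $v=v_o$, and scale $f=f_{o^-}$ so that $f(v)=1$. Let $H_\psi\in\af$ be dual to $\psi$ under $\kappa$. Then $f(Xv)=\kappa(H_\psi,X)$ for all $X\in\g$, while $pv=0$ and $[H_\psi,q]=-(\psi,\alpha)q$. Normalizing factors do not affect a mixed derivative, so the left side of (\ref{hessian}) equals
\[\partial_s\partial_t\big|_{s=t=0}\log f(e^{-sp}e^{tq}v)=-f([p,q]v)=-\kappa(H_\psi,[p,q])=-(\psi,\alpha)\kappa(p,q).\]

\begin{prop}\label{sign}
For distinct regular points $s,t$, we have $\Omega(\tau(s),\tau(t))\geq0$. Moreover, for every proximal module $W$ with highest weight supported in $\Theta$, we have $b_W>1$ on the image under $\xi$ of every cyclically ordered quadruple.
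\end{prop}

\begin{proof}
Let $s'\to s$ and $t'\to t$ from the positive side. The non-negative number $\log b_V(\xi(s),\xi(s'),\xi(t),\xi(t'))$ is a mixed second difference of the smooth function $\log k_V$. Divide it by $|\xi(s')-\xi(s)|\,|\xi(t')-\xi(t)|$ and pass to the limit. Since $(\chi,\alpha)>0$ for $\alpha\in\Theta$, formula (\ref{hessian}) gives the first claim.

Let $\alpha(t)$ denote the type of $\tau(t)$. For disjoint arcs $[s,s']$ and $[t,t']$ with $s,s',t,t'$ in cyclic order, the fact that $\xi$ is Lipschitz gives
\begin{equation}\label{integral}
\log b_W\big(\xi(s),\xi(s'),\xi(t),\xi(t')\big)=\int_s^{s'}\!\!\int_t^{t'}(\psi,\alpha(y))\,\Omega\big(\xi'(x),\xi'(y)\big)\,dy\,dx.
\end{equation}
The integrand is non-negative. If the integral vanished, it would vanish on all smaller boxes. By Lemma \ref{separate}, the line $[v_{\xi(y)}]\subset W$ would then be constant for $y\in[t,t']$, contrary to Lemma \ref{dense}(2).
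\end{proof}

\subsection{Proof in the general case.}\label{general}
Following \cite{GW2}, $G$ has a \emph{$\Theta$-positive structure} if, for each $\alpha\in\Theta$, there is a non-zero $L^\circ$-invariant closed convex cone $c_\alpha\subset\uf_\alpha$ that contains no line. Any $c_\alpha$ may be replaced by $-c_\alpha$. A split group has a $\Delta$-positive structure, in which the $c_\alpha$ are half-lines. Let $U^{\geq0}$ be the semigroup generated by the sets $\exp(c_\alpha)$, and let $U^{>0}$ be its interior in $U$. A tuple of flags is \emph{positive} if, for some choice of the signs of the cones, it is a $G$-translate of
\[(o^-,\ u_1o^-,\ u_1u_2o^-,\ \dots,\ u_1\cdots u_mo^-,\ o),\qquad u_i\in U^{>0}.\]
A representation is \emph{$\Theta$-positive} if there is an equivariant map $\bd\to\F_\Theta$ that sends cyclically ordered tuples to positive tuples. We use the following known results.

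\begin{thm}\label{known}
Suppose that $G$ has a $\Theta$-positive structure.
\begin{enumerate}
\item \textup{(Guichard-Wienhard \cite{GW2}.)} The set $U^{>0}$ is a connected component of $\{u\in U: uo^-\text{ is transverse to }o^-\}$, and its closure is $U^{\geq0}$.
\item \textup{(Guichard-Labourie-Wienhard \cite{GLW}.)} A $\Theta$-positive representation is $\Theta$-Anosov, and its limit curve sends cyclically ordered tuples to positive tuples.
\item \textup{(Theorem A of \cite{BGLPW}.)} If the highest weight of a proximal module $W$ is a multiple of $\omega_\alpha$ with $\alpha\in\Theta$, then $b_W>1$ on positive quadruples.
\item \textup{(Theorem 1.15 of \cite{FG}.)} If $G$ is split, the $\Delta$-positive representations are exactly the Hitchin representations.
\end{enumerate}
\end{thm}

\begin{prop}\label{positive}
Let $\rho$, $V$ and $\Theta$ be as in Section \ref{curve}. If $G$ has a $\Theta$-positive structure, then $\rho$ is $\Theta$-positive.
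\end{prop}

\begin{proof}
\emph{The two halves of each type.} Let $\alpha\in\Theta$. By irreducibility, $c_\alpha$ spans $\uf_\alpha$, so it contains a vector with a non-zero component on the line $\g_\alpha$. Apply $e^{s\alpha(H)}\Ad(\exp(-sH))$, with $H$ in the open Weyl chamber, and let $s\to\infty$. This shows that $c_\alpha$ contains a half-line of $\g_\alpha$. The centralizer of $\af$ meets every component of $L$, so $\Ad(L)\g_\alpha=\Ad(L^\circ)\g_\alpha$. Hence $\Ad(L)\g_\alpha\setminus\{0\}$ has exactly two connected components, one in $c_\alpha$ and one in $-c_\alpha$.

The minimal parabolic subgroup $P_\Delta$ preserves the line $\g_{-\alpha}\subset T_o\F_\Theta$. So the set of tangent lines of type $\alpha$ is the image of $\F$ under a continuous $G$-equivariant map, and is compact. Thus the rays of type $\alpha$ at any flag form two disjoint compact connected sets, which we call \emph{halves}. The set of pairs of rays of type $\alpha$ that are based at the same flag and lie in different halves is closed and $G$-invariant.

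Let $\T_\alpha$ be the closure of the set of pairs $(t,\tau(t))$ with $t$ regular of type $\alpha$. It is compact and $\Gamma$-invariant, and it is non-empty by Proposition \ref{tangent}. By minimality, its fiber $\T_\alpha(t)$ is non-empty for every $t\in\bd$.

\emph{Each fiber lies in one half.} Suppose that $q_1,q_2\in\T_\alpha(t)$ lie in different halves. Choose flags $F_1,F_2\in\F$ that map to the lines containing $q_1,q_2$, and apply Lemma \ref{dense}(1) to $(t,F_1)$ and $(t,F_2)$. The two lines, translated by $C^n\gamma$, converge to one and the same line at $\xi(C^+)$. The two rays stay in different halves, so along a subsequence they converge to opposite rays. Thus there is a vector $q$ such that $\T_\alpha(C^+)$ contains the rays of both $q$ and $-q$. By Proposition \ref{sign} and continuity,
\[\Omega(\tau(s),q)=0\quad\text{for all regular }s\neq C^+.\]
Put $v=v_{\xi(C^+)}$, and let $w\in V$ be the derivative of $y\mapsto v_y$ in the direction $q$. It is not a multiple of $v$. The function $s\mapsto f_{\xi(s)}(w)/f_{\xi(s)}(v)$ is locally Lipschitz on $\bd\setminus\{C^+\}$, and by (\ref{hessian}) its derivative vanishes almost everywhere. So it is a constant $c$, and every $f_{\xi(s)}$ with $s\neq C^+$ kills $w-cv\neq0$. This contradicts Lemma \ref{dense}(2).

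\emph{Integration.} Fix $t_\infty\in\bd$ and conjugate so that $\xi(t_\infty)=o$. On the interval $I=\bd\setminus\{t_\infty\}$, write $\xi(t)=u(t)o^-$ with $u:I\to U$ locally Lipschitz. For each $\alpha\in\Theta$ and $t\in I$, the rays of $u(t)^{-1}\T_{\iota\alpha}(t)$ all lie in $c_\alpha$ or all lie in $-c_\alpha$. The two cases define disjoint closed subsets of $I$, so only one of them occurs. After changing the signs of some of the cones, we get
\[u(t)^{-1}u'(t)\in c:=\bigoplus_{\alpha\in\Theta}c_\alpha\quad\text{for almost every }t\in I.\]
The semigroup $U^{\geq0}$ is closed, so it contains $\exp(c)$ by the Lie product formula. Approximating $u^{-1}u'$ in $L^1$ by step functions with values in $c$, we see that $u(s)^{-1}u(t)\in U^{\geq0}$ for $s<t$. Since $\xi(s)$ and $\xi(t)$ are transverse, Theorem \ref{known}(1) gives $u(s)^{-1}u(t)\in U^{>0}$.

So for $t_0<\dots<t_m$ in $I$, the tuple $(\xi(t_0),\dots,\xi(t_m),\xi(t_\infty))$ is positive. For the opposite direction around the circle, reverse the signs of all the cones. As $t_\infty$ was arbitrary, $\rho$ is $\Theta$-positive.
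\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
If $A$ and $B$ cross, so do $B^{-1}$ and $A^{-1}$. Since $\lambda(g^{-1})=\iota\lambda(g)$, the crossing inequality for $\chi$ implies the one for $\chi\circ\iota$, and hence the one for $\chi+\chi\circ\iota$. Let $V$ be a proximal module whose highest weight is a multiple of this sum. By Proposition \ref{monotone}(1), $\rho$ is $V$-monotone, so Section \ref{curve} applies. Part (1) follows from Propositions \ref{graph} and \ref{tangent}. Part (2) follows from Proposition \ref{sign} and Lemma \ref{formula}. Part (3) is Proposition \ref{positive}.

Conversely, let $\rho$ be $\Theta$-positive. By parts (2) and (3) of Theorem \ref{known} and Lemma \ref{formula}, each $\ell^{\omega_\alpha}_\rho$ with $\alpha\in\Theta$ satisfies the crossing inequality. Hence so does $\ell^\chi_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
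Suppose that $\ell_\rho$ satisfies the crossing inequality. By Proposition \ref{monotone}(2), Section \ref{curve} applies with $\Theta=\Delta$. So $\dim\g_\alpha=1$ for all simple roots $\alpha$, and $\g_{2\alpha}=[\g_\alpha,\g_\alpha]=0$. Using the Weyl group, we see that all root spaces are lines. The compact part of the centralizer of $\af$ in $\g$ must then act trivially on every root space. The root spaces generate $\g$, because there are no compact factors. So this compact part is zero, and $G$ is split. By Proposition \ref{positive} and Theorem \ref{known}(4), $\rho$ is Hitchin.

Conversely, let $\rho$ be Hitchin, let $A$ and $B$ cross, and put $v=\lambda(\rho(AB))$. Every $\ell_\rho^{\omega_\alpha}$ satisfies the crossing inequality, and $\langle v,\cdot\rangle$ is a non-negative combination of the $\omega_\alpha$. Therefore
\[\|v\|^2\leq\big\langle v,\lambda(\rho(A))+\lambda(\rho(B))\big\rangle\leq\|v\|\big(\ell_\rho(A)+\ell_\rho(B)\big).\qedhere\]
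\end{proof}

\section{Further remarks.}

We now prove the corollaries, give examples that show the limits of the theorems, and return to the collar lemma.

\subsection{Corollaries.}

\begin{proof}[Proof of Corollary \ref{all}]
Projecting $H$ to a reductive Levi factor does not change Jordan projections, so it does not change translation lengths. The Levi factor preserves a totally geodesic subspace $X\times\R^m$. Here $X$ is the symmetric space of its non-compact simple factors, and the action on $\R^m$ is by translations. So there is a homomorphism $z:\Gamma\to\R^m$ such that the translation length of $\rho(A)$ is the norm of $(\lambda(\bar\rho(A)),z(A))\in\af\oplus\R^m$.

If $X$ is a point or $\bar\rho$ is Hitchin, the crossing inequality follows from Theorem \ref{main} and the triangle inequality. Conversely, assume the crossing inequality, and that $X$ is not a point. In the proof of Proposition \ref{monotone}(2), replace $\lambda$ by $(\lambda,z)$. Since $z(A_n)+z(B_n)-z(A_nB_n)=0$, we again obtain $\langle\lambda(C),\beta\rangle\geq0$. The rest of the proof of Theorem \ref{main} applies to $\bar\rho$ without change.
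\end{proof}

The metric in the next proof is the usual Crofton metric of a geodesic current, as in \cite{BIPP}, and the current is the one of \cite{MZ}.

\begin{proof}[Proof of Corollary \ref{metric}]
Let $\ell$ be the marked length spectrum of a length metric on $S$, and let $d$ be the lifted metric. If $A$ and $B$ cross, choose loops representing them whose lengths are within $\epsilon$ of $\ell(A)$ and $\ell(B)$. The lifts invariant under $A$ and $B$ have linked endpoints, so they meet at a point $p$. Then
\[\ell(AB)\leq d(p,ABp)\leq d(p,Ap)+d(p,Bp)\leq\ell(A)+\ell(B)+2\epsilon.\]

Conversely, suppose that $\ell_\rho^\chi$ satisfies the crossing inequality. After scaling, $\chi$ is the highest weight of a proximal module $V$, and Section \ref{curve} applies. Identify the universal cover of $S$ with the hyperbolic plane. The integrand in (\ref{integral}), with $W=V$, defines a $\Gamma$-invariant measure $\mu$ on the space of oriented geodesics. It has full support by Proposition \ref{sign}. The geodesics through a given point form a graph in $\bd\times\bd$, so they form a null set. Put
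\[d(p,q):=\tfrac14\,\mu\{\text{oriented geodesics separating $p$ from $q$}\}.\]
This is a $\Gamma$-invariant continuous metric that is additive along hyperbolic geodesics. So it is a length metric inducing the usual topology, and each $A\neq1$ attains its minimal displacement on its hyperbolic axis.

Let $z\neq A^\pm$. The geodesics that cross the axis towards the side containing $z$ have a fundamental domain for $\langle A\rangle$ of the form $[A^-,A^+]\times[Az,z]$. Its measure is
\[\log b_V\big(\xi(A^-),\xi(A^+),\xi(Az),\xi(z)\big)=\ell^\chi_\rho(A)+\ell^\chi_\rho(A^{-1})=2\ell^\chi_\rho(A).\]
There are two sides, so the minimal displacement is $\ell_\rho^\chi(A)$.

If $\chi$ has support $\Delta$, the crossing inequality forces $G$ to be split, as in the proof of Theorem \ref{main}. The last assertion then follows from Theorems \ref{weights} and \ref{known}(4).
\end{proof}

Unlike the Anosov property, the crossing inequality is evidently a closed condition. This has the following consequence for an arbitrary pair $(G,\Theta)$ with $\Theta=\iota\Theta$.

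\begin{cor}
A Zariski dense limit of $P_\Theta$-positively ratioed representations is $\Theta$-Anosov, with rectifiable limit curve.
\end{cor}

\begin{proof}
Let $\chi=\sum_{\alpha\in\Theta}\omega_\alpha$. By Theorem 1.1 of \cite{MZ}, the function $\ell^\chi$ of a $P_\Theta$-positively ratioed representation is the intersection number with a geodesic current. So it satisfies the crossing inequality. This passes to the limit, and Theorem \ref{weights}(1) applies.
\end{proof}

\subsection{Examples without a positive structure.}\label{examples}
The function $l_\rho$ on representations in $PGL(n,\R)$ corresponds to the weight $\omega_1+\omega_{n-1}$. For $n\leq3$ this weight has support $\Delta$, so the crossing inequality for $l_\rho$ characterizes the Hitchin representations among Zariski dense ones. We do not know whether this holds for $n=4$.

It fails for $n\geq5$. Consider the direct sum of the trivial representation and an $(n-1)$-dimensional irreducible representation of $SL(2,\R)$, composed with a lift of a Fuchsian representation. It has the transversality properties $H_1$ and $H_{n-1}$ of \cite{BP}, and these are open conditions. By Theorem 5.3 of \cite{BP} and Lemma \ref{formula}, $l_\rho$ satisfies the crossing inequality for all small deformations $\rho$. None of them is Hitchin, since Hitchin representations form a union of components and are irreducible \cite{Lab1}. Some of them are Zariski dense, at least when the genus is large \cite{KP}.

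Also, no finite set of crossing pairs is enough in Theorem \ref{main}. A Fuchsian representation satisfies every crossing inequality strictly, so any finitely many of them persist for nearby representations in $PSL(2,\C)$.

\subsection{Comparison with the collar lemma.}
A collar inequality of the kind in Corollary \ref{collar} cannot characterize Hitchin representations, because it holds whenever all lengths exceed $\log3$. The corollary says that the crossing inequality is the stronger property. For Hitchin representations, Lee and Zhang proved the same bound with $1$ in place of $4$, together with finer bounds that depend on $n$ \cite{LZ}. The argument below also covers the irreducible examples of Section \ref{examples} with connected Zariski closure. It uses rectifiability to bound a growth rate, an idea found in Pozzetti-Sambarino-Wienhard \cite{PSW}.

\begin{proof}[Proof of Corollary \ref{collar}]
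The Zariski closure of $\rho(\Gamma)$ is semisimple and non-compact. Let $\bar\rho:\Gamma\to G$ be as in Corollary \ref{all}. If $\psi$ is the highest restricted weight of $\C^n$, then $l_\rho=\ell^\chi_{\bar\rho}$ with $\chi=\psi+\psi\circ\iota$. By Theorem \ref{weights}, $\bar\rho$ is Anosov with a rectifiable limit curve $\xi$. In particular, $\rho$ is discrete and faithful. Let $d$ be the metric constructed in the proof of Corollary \ref{metric}, and let $p$ be the point where the hyperbolic axes of $A$ and $B$ meet. Then $d(p,Ap)=l_\rho(A)$ and $d(p,Bp)=l_\rho(B)$.

The span of $\Ad\,\bar\rho(\Gamma)$ is a semisimple algebra, so its trace form is non-degenerate. Also, the spectral radius of $\Ad\,\bar\rho(\gamma)$ is at most $e^{l_\rho(\gamma)}$. Hence there are a finite set $R\subset\Gamma$ and constants $C_i$ such that, for all $\gamma\in\Gamma$,
\[\|\Ad\,\bar\rho(\gamma)\|\leq C_1\max_{r\in R}|\tr\,\Ad\,\bar\rho(\gamma r)|\leq C_2\max_{r\in R}e^{l_\rho(\gamma r)}\leq C_3e^{d(p,\gamma p)}.\]
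The Lipschitz constant of $g\in G$ on $\F_\Theta$ is at most a fixed multiple of $\|\Ad\,g\|$. Applying this to $g=\bar\rho(\gamma)^{-1}$, we see that for any interval $I$ there is $c>0$ with
\[\mathrm{length}\big(\xi(\gamma I)\big)\geq c\,e^{-d(p,\gamma p)}\quad\text{for all }\gamma\in\Gamma.\]

The subgroup $\langle A,B\rangle$ is free on $A$ and $B$ and has infinite index. It therefore has a non-empty domain of discontinuity in $\bd$, and we can choose $I$ so that its translates under $\langle A,B\rangle$ are pairwise disjoint. Since $\xi$ has finite length, $\sum_{\gamma\in\langle A,B\rangle}e^{-d(p,\gamma p)}$ converges. By the triangle inequality, the words $A^{i_1}B^{j_1}\cdots A^{i_m}B^{j_m}$ with non-zero exponents contribute at least
\[\bigg(\frac{2}{e^{l_\rho(A)}-1}\cdot\frac{2}{e^{l_\rho(B)}-1}\bigg)^m\]
to this sum. Summing over $m\geq1$, we conclude that the number in parentheses is less than $1$.
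\end{proof}

\end{document}
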